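# The tempered fundamental group determines a $p$-adic hyperbolic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between the tempered fundamental groups of two hyperbolic curves over $\mathbf C_p$ comes from a unique isomorphism of the curves, semilinear over a continuous automorphism of $\mathbf C_p$. No Galois action is given, and the curves need not be defined over $\overline{\mathbf Q}_p$. It follows that the outer automorphism group of the tempered fundamental group of $\mathbf P^1\setminus\{0,1,\infty\}$ is $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)\times S_3$, and that André's $p$-adic Grothendieck–Teichmüller group is $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$. We also prove resolution of nonsingularities for all hyperbolic curves over $\mathbf C_p$.

## 1. Results

Write $C=\mathbf C_p$, with $|p|=1/p$. Let $G=\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$, which is the group of continuous automorphisms of $C$. A *curve* is a smooth connected algebraic curve over $C$, and a *cover* is a connected finite étale cover. A *$G$-isomorphism* of curves is an isomorphism of schemes lying over an element of $G$. It induces an outer isomorphism of André's tempered fundamental groups.

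**Theorem A.** *For all hyperbolic curves $X,Y$ over $C$, the map*
$$\mathrm{Isom}_G(X,Y)\longrightarrow \mathrm{Isom}\big(\pi_1^{\rm temp}(X),\pi_1^{\rm temp}(Y)\big)/\mathrm{Inn}$$
*is bijective, where isomorphisms on the right are those of topological groups.*

André [An, §8.6] defined subgroups $GT_p\subset GT_p^{(4)}$ of $\mathrm{Out}\,\pi_1^{\rm temp}(\mathbf P^1_C\setminus\{0,1,\infty\})$ that contain $G$. His local Grothendieck–Teichmüller group $\widehat{GT}_p$ is the closure of $GT_p$ in $\widehat{GT}$.

**Corollary B.**

1. $\mathrm{Out}\,\pi_1^{\rm temp}(\mathbf P^1_C\setminus\{0,1,\infty\})=G\times S_3$.
2. $GT_p=GT_p^{(4)}=\widehat{GT}_p=G$.

We deduce Theorem A from a statement about profinite groups. Call a closed subgroup of $\Pi_X=\pi_1^{\text{ét}}(X)$ *elliptic* if, for every Galois cover $X'\to X$, it fixes a point of the geometric realization of the dual graph of the stable reduction of $X'$.

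**Theorem C.** *Let $X,Y$ be hyperbolic curves. An isomorphism $\alpha:\Pi_X\to\Pi_Y$ is induced, up to conjugation, by a $G$-isomorphism if and only if $\alpha$ and $\alpha^{-1}$ preserve elliptic subgroups. The $G$-isomorphism is unique.*

The proof passes through the following result.

**Theorem D (resolution of nonsingularities).** *Every type 2 point of a hyperbolic curve over $C$ lies under a point of positive genus on some cover.*

### Previous work

André [An] proved that $G$ is the intersection of $\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$ with the outer automorphism group in Corollary B(1). He asked whether that outer automorphism group is profinite, and whether it surjects onto $GL_2(\widehat{\mathbf Z})$. The answers are yes and no (§7). He obtained $GT_p=G$ only under the hypothesis $\widehat{GT}=\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$.

To my knowledge, the strongest later results are the following.

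- Mochizuki [M2] recovered the dual graph of the stable reduction from $\pi_1^{\rm temp}$.
- Lepage recovered the metric on this graph for Mumford curves [L1]. For curves satisfying resolution of nonsingularities, he recovered the Berkovich space as a topological space [L2, L3].
- The group $\pi_1^{\rm temp}$ was known to determine the isomorphism class of once-punctured Tate curves over $\overline{\mathbf Q}_p$ (Lepage [L2]) and of genus $0$ curves over $\overline{\mathbf Q}_p$ (Tsujimura [Ts2]). These results do not say that a given isomorphism of groups is geometric.
- Tsujimura [Ts1] constructed a retraction of a $p$-adic Grothendieck–Teichmüller group onto $G$.
- After Tamagawa [Ta] and Lepage [L2], Mochizuki and Tsujimura [MT] proved resolution of nonsingularities for curves over $p$-adic local fields. They deduced the absolute Grothendieck conjecture, which concerns the *arithmetic* fundamental group, and showed that the various $p$-adic versions of $\widehat{GT}$ coincide with one another. They have also reported work in progress on $\widehat{GT}$ itself [M3].
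- Starting from [MT], the preprints [O1, O2] realize local extensions by global étale covers, for curves over $p$-adic local fields, and apply this to the section conjecture.

I know of no hyperbolic curve for which Theorem A was previously known. Theorem D is new for general curves not defined over $\overline{\mathbf Q}_p$. Our proofs use no result of [MT], [M3], [O1] or [O2].

### Method

A character of an open subgroup of $\Pi_X$ with values in $\mathbf Z_p$ has a Hodge–Tate differential form. We show that these forms are dense in the completed cotangent line at every point of the universal cover (§4). We also show that the group determines their absolute values up to one constant (§6). Every holomorphic form is therefore a local uniform limit of group-theoretic objects, and can be transported from $X$ to $Y$. The transport is additive and preserves zeros, which forces it to be semilinear. The canonical embedding then recovers the curve, as in [M1].

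The use of zeros of Hodge–Tate forms and of splitting radii comes from Lepage [L2, L3]. Step 1 of Proposition 3.1 adapts the exterior sheet construction of [O1].

## 2. Preliminaries

### 2.1. Notation

We use the same letter for a curve and its Berkovich space. We use freely the theory of skeleta and semistable models, GAGA, and the algebraicity of proper smooth analytic curves [Be, BPR]. The *genus* of a type 2 point is that of its residue curve. Under a finite map, the preimages of a point of positive genus have positive genus.

Fix a prime $\ell\ne p$ and a compatible system of roots of unity. Classes in $H^1(X,\mu_N)$ and $H^1(X,\mathbf Z_p(1))$ are then characters of $\Pi_X$. The Kummer class of a unit $u$ is written $\kappa(u)$.

Let $X$ be hyperbolic, with smooth compactification $\overline X$. The points of $\overline X\setminus X$ are the *cusps*. Fix a universal pro-cover of $X$, let $X'$ run over its finite levels, and put
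$$\widehat X=\varprojlim \overline{X'} .$$
This is a compact space on which $\Pi_X$ acts, and $\widehat X/\Pi_{X'}=\overline{X'}$. For $x\in\widehat X$, let $x'$ and $x_0$ be its images in $\overline{X'}$ and $\overline X$, and let $D_x$ be its stabilizer. If $X''\to X'$ is any cover and $x''$ lies over $x'$, then $X''$ can be identified with a level so that $x$ maps to $x''$.

We call a point *classical* if it has type 1 and is not a cusp. Classical points are dense in $\widehat X$, and so are type 2 points. If $x$ is a cusp, then $D_x\cong\widehat{\mathbf Z}$. Otherwise put $L_x=\bigcup_{X'}\mathcal H(x')$, so that $D_x=\mathrm{Gal}(L_x/\mathcal H(x_0))$.

Each $\overline{X'}$ retracts equivariantly onto its stable dual graph. By compactness, *a closed subgroup is elliptic exactly when it lies in some $D_x$.*

### 2.2. Torsors of order $\ell$

The *support* of $c\in H^1(X,\mu_\ell)$ is the set of points of $\overline X$ on whose decomposition group $c$ is nonzero. These are the points with a single preimage in the compactified torsor.

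Take a skeleton of $X$, including its rays to the cusps. Since $\ell\ne p$, a $\mu_\ell$-torsor is trivial on a disc and is determined on an annulus by a residue in $\mathbf Z/\ell$. It induces a torsor on the punctured residue curve of each vertex. Every family of such torsors, with opposite residues at the two ends of each finite edge, arises in this way (see [ABBR, §7]). This gives the following facts.

- **(T1)** A support is a finite union of type 2 points and closed edges. The edges are those with nonzero residue, and the residues at each type 2 vertex sum to zero.
- **(T2)** Every connected component of a support is a support. Every embedded circle is a support.
- **(T3)** If $v$ has positive genus and $U$ is a neighbourhood of $v$, there is a $\mu_\ell$-torsor on $\overline X$ with support $\{v\}$ that is trivial outside $U$.

For (T3), lift a nontrivial étale torsor of the residue curve to a small neighbourhood of $v$, and glue it to the trivial torsor.

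Call a support *minimal* if it is minimal among infinite supports. By (T1) and (T2), minimal supports are connected, and embedded circles are minimal supports.

### 2.3. Hodge–Tate forms

Let $U$ be a smooth rigid curve over $C$, and let $\nu:U_{\text{proét}}\to U_{\text{ét}}$ be the projection. Put $\widehat{\mathcal O}^+=\varprojlim\mathcal O^+/p^n$ and $\widehat{\mathcal O}=\widehat{\mathcal O}^+[1/p]$. We use the following results [S, §3, especially Theorem 3.20, Proposition 3.23 and Lemma 3.24].

- **(H1)** $\nu_*\widehat{\mathcal O}=\mathcal O$.
- **(H2)** $R^1\nu_*\widehat{\mathcal O}(1)=\Omega^1$. The resulting $\mathbf Z_p$-linear map $\mathrm{HT}:H^1(U,\mathbf Z_p(1))\to\Omega^1(U)$ is functorial and satisfies $\mathrm{HT}(\kappa(u))=du/u$.
- **(H3)** If $U$ is proper, the image of $\mathrm{HT}$ spans $\Omega^1(U)$ over $C$.

**Lemma 2.1** (cf. [L3]). *Let $\Delta=\{|t|<1\}$ and $c\in H^1(\Delta,\mathbf Z_p(1))$. On each closed subdisc $|t|\le r$, we have $c=\kappa(u)$ for a unit $u$ with $u(0)=1$. If $c\equiv0 \bmod p^n$, then $|\mathrm{HT}(c)/dt|\le|p|^n$ on $\Delta$.*

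*Proof.* A slightly larger closed disc has trivial Picard group. On it, $c\equiv\kappa(u_k)\bmod p^k$ and $u_{k+1}=u_kv_k^{p^k}$, for units with $u_k(0)=v_k(0)=1$. On $|t|\le r$, the numbers $|v_k-1|$ are bounded by a constant less than $1$. Hence $u=\lim u_k$ exists there, and $u/u_k$ is a $p^k$-th power. So $c=\kappa(u)$.

If $c\equiv0\bmod p^n$, then $u=v^{p^n}$ for a unit $v$, so $|u'/u|\le|p|^n/r$. Let $r\to1$. ∎

Suppose that $c$ is a class on an algebraic curve and $t$ is a parameter at a cusp. Then $c-a\kappa(t)$ extends over the cusp for some $a\in\mathbf Z_p$. So $\mathrm{HT}(c)$ has at most a simple pole there, with residue $a$.

The next lemma is due to Lepage [L2] for odd $p$. We also need $p=2$.

**Lemma 2.2.** *Suppose that $\mathrm{HT}(c)$ has a simple zero at a classical point $a$. Then every neighbourhood of $a$ contains the image of a point of positive genus of the torsor $c \bmod p^n$, for some $n$.*

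*Proof.* Near $a$, write $c=\kappa(u)$ with $u(a)=1$. Then $\log u$ has a double zero. So $u=\exp(t^2)$ for a coordinate $t$ on an arbitrarily small disc $|t|<r$. Put $t=p^{n/2}\tau$. The torsor $z^{p^n}=u$ over this disc is the open subset $|z^{p^n}-1|<r^2$ of
$$\mathcal Z=\{(z,\tau): |z-1|<1,\ \tau^2=\log z\}.$$
These subsets exhaust $\mathcal Z$, so it suffices to find a point of positive genus on $\mathcal Z$.

For odd $p$, put $z=1+\pi w$ with $\pi^{p-1}=-p$ and $|w|\le1$. Then $\pi^{-1}\log z$ reduces to $w-w^p$. The curve $y^2=w-w^p$ has genus $(p-1)/2$.

For $p=2$, choose $\pi^2=2$, $i^2=-1$, and a unit $A$ with $A^3+A+\pi i=0$. Put $\beta=\pi/A$ and $q=Aw+iw^2$. On $|w|\le 1$ we have
$$q^2+\beta q=\pi w-w^2+2Aiw^3-w^4,$$
$$\log(1+\pi w)=\pi w-w^2-w^4-2w^8+(\text{terms of norm}<|2|).$$
The logarithm maps $|z-1|<1$ onto $C$, so we may choose $z_0$ with $\log z_0=\beta^2/4$. Substitute $z=z_0(1+\pi w)$ and $\tau=\beta/2+q+\beta y$. The equation of $\mathcal Z$ becomes
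$$\beta^2(y^2+y)+2\beta qy=\log(1+\pi w)-q^2-\beta q .$$
After division by $\beta^2$, it reduces to $y^2+y=w^3+w^8$. This Artin–Schreier curve is isomorphic to $y^2+y=w^3+w$, of genus $1$. ∎

**Lemma 2.3.** *Let $x$ be a point of type 2, 3 or 4 on a curve, and let $t$ be a nonconstant rational function. Then $d/dt$ extends to a continuous derivation of $\mathcal H(x)$, and $|g'/g|$ is bounded on $\mathcal H(x)^\times$. On the $t$-line, the bound is $1/r$, where $r=\inf_{a\in C}|t-a|(x)>0$ is the radius of $x$.*

*Proof.* On the line, factor a rational function $g$ into linear factors. In general, $\mathcal H(x)$ is a finite extension of $\mathcal H(t(x))$, and the Leibniz rule in a basis gives the bound. ∎

## 3. Making torsors global

Until Corollary 3.3, $X$ is proper of genus at least $2$. Call $a\in X(C)$ *accessible* if every neighbourhood of $a$ contains the image of a point of positive genus on some cover of $X$. The accessible points form a closed subset of $X(C)$.

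**Proposition 3.1.** *Let $S$ be a finite set of accessible points, let $c\in H^1(X\setminus S,\mu_N)$, and let $K\subset X\setminus S$ be compact. There are a cover $X'\to X$, a section $e$ of it over an open neighbourhood of $K$, and a class $c'\in H^1(X',\mu_N)$, such that $e^*c'=c$ on that neighbourhood.*

*Proof.* We may assume that $S=\{s_1,\dots,s_m\}$ is nonempty. Choose disjoint closed discs $\{|t_i|\le1\}$ centred at the $s_i$ and disjoint from $K$. Take them so small that $c=\kappa(t_i^{r_i})$ on the punctured discs. The integers $r_i$ can be chosen with sum $0$.

Choose $\rho<\delta<1$ in $|C^\times|$ such that the series $(1+x)^{1/N}$ converges for $|x|<\delta$. Put
$$B_i=\{|t_i|\le\rho\},\qquad E=X\setminus\bigcup_i\{|t_i|<\rho\}.$$
These sets are compact and connected, as are the intersections $E\cap B_i$.

A *piece* of a cover of $X$ is a connected component of the preimage of $E$ or of some $B_i$. Call two distinct pieces adjacent if they meet. This defines a finite connected graph. Under a map of covers, each piece surjects onto a piece, so walks in these graphs lift.

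*Step 1. There is a cover $X'$ with a section $e$ over $E$ such that the pieces other than $e(E)$ have connected union.*

By accessibility, there is a Galois cover $Z$ in which every piece over $B_i$ contains a point of positive genus lying over $\{|t_i|<\rho\}$. Choose a piece $F_0$ over $E$, an adjacent piece $P_i$ over each $B_i$, and such a point $v_i\in P_i$.

By (T3), there is a $\mu_\ell$-torsor $Z_1\to Z$ that is trivial over $F_0$ and has a single point over each $v_i$. The preimage of $F_0$ consists of $\ell$ copies $F^1,\dots,F^\ell$. The preimage $P_i'$ of $P_i$ is connected and meets every copy. So for $i\neq j$ we have a closed walk $F^1,P_i',F^2,P_j',F^1$.

Let $Z_2$ be a Galois cover of $X$ dominating $Z_1$. Lift the infinite repetition of this walk to $Z_2$. Some piece $F$ over $F^1$ is visited twice. Between two consecutive visits, we find a walk avoiding $F$ that joins a neighbour of $F$ over $B_i$ to a neighbour of $F$ over $B_j$. The Galois group is transitive on the pieces over $E$. Hence one fixed $F$ has such a walk for every pair $i\ne j$.

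Put $X'=Z_2/\mathrm{Stab}(F)$. The image of $F$ maps isomorphically to $E$, which defines $e$. Since $F$ is the only piece over $e(E)$, our walks descend to walks avoiding $e(E)$. Since $E\cap B_i$ is connected, $e(E)$ has exactly one neighbour over each $B_i$. Thus all its neighbours can be joined without passing through it, which proves the claim.

*Step 2. Gluing.*

Let $R$ be the complement in $X'$ of $e\big(X\setminus\bigcup_i\{|t_i|<1\}\big)$. It is open, and it is connected by Step 1. Its ends are the annuli $e(\{\rho<|t_i|<1\})$. Along each of them, glue in the disc $\{|t_i|>\rho\}\subset\mathbf P^1$, with its point $\infty_i$. The result is a connected smooth proper curve $\overline R$.

The group $\mathrm{Pic}^0(\overline R)$ is divisible. So there is a rational function $g$ on $\overline R$ with
$$\mathrm{div}(g)\equiv-\textstyle\sum_i r_i\infty_i \pmod N .$$
On the $i$-th new disc, $g$ is the product of $t_i^{r_i}$, the $N$-th power of a meromorphic function, and a unit $u_i$ with $u_i(\infty_i)=1$. We have $|u_i-1|\le\rho/|t_i|$, so $u_i$ is an $N$-th power where $|t_i|>\rho/\delta$. Therefore $g$ defines a $\mu_N$-torsor on $R$ that is isomorphic to $c$ on each annulus $e(\{\rho/\delta<|t_i|<1\})$.

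The open sets $R$ and $e\big(X\setminus\bigcup_i\{|t_i|\le\rho/\delta\}\big)$ cover $X'$ and meet exactly in these annuli. Glue the torsor of $g$ on the first set to the torsor $c$ on the second. By GAGA the result is algebraic, and it is the required $c'$. ∎

**Theorem 3.2.** *Every point of $X(C)$ is accessible. Hence Proposition 3.1 holds for every finite $S\subset X(C)$.*

*Proof.* We first note:

($*$) If $S$ is a finite set of accessible points and $c\in H^1(X\setminus S,\mathbf Z_p(1))$, then every simple zero of $\mathrm{HT}(c)$ on $X\setminus S$ is accessible.

Indeed, Lemma 2.2 gives a point of positive genus on some torsor $c\bmod p^n$, over a point $x$ in any given neighbourhood of the zero. Apply Proposition 3.1 to this torsor with $K=\{x\}$. A component of the torsor $c'$ is a cover of $X$ with a point of positive genus over $x$.

By (H3), there are classes on $X$ whose Hodge–Tate forms $\omega_1,\omega_2$ are linearly independent over $C$. Put $f=\omega_1/\omega_2$. For all but finitely many integers $\lambda$, the points of $f^{-1}(\lambda)$ are simple zeros of $\omega_1-\lambda\omega_2$. By ($*$) with $S=\emptyset$, these fibres are accessible.

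Now let $\theta\in\overline{\mathbf Q}$ be a noncritical value of $f$, with minimal polynomial $P\in\mathbf Q[T]$ of degree $d$. Choose $d+2$ distinct integers $\lambda_k\ne\theta$ with accessible fibres. By partial fractions, there are integers $b\ne0$ and $n_k$, with $\sum n_k=0$, such that
$$\frac{bP(T)}{\prod_k(T-\lambda_k)}=\sum_k\frac{n_k}{T-\lambda_k}.$$
The function $u=\prod_k(f-\lambda_k)^{n_k}$ is a unit outside $\bigcup_k f^{-1}(\lambda_k)$. The form $du/u$ has a simple zero at each point of $f^{-1}(\theta)$. By ($*$), these points are accessible. As $\theta$ varies they form a dense subset of $X(C)$, because $f$ is open and $\overline{\mathbf Q}$ is dense in $C$. ∎

**Corollary 3.3.** *Let $X$ be any hyperbolic curve and let $x\in\widehat X$ have type 2, 3 or 4. Then $L_x^\times$ is divisible. If $x$ has type 2, then some $x'$ has positive genus. In particular, Theorem D holds.*

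*Proof.* Let $g\in\mathcal H(x')^\times$. We may assume that $\overline{X'}$ has genus at least $2$. Elements close to $1$ are $N$-th powers, so we may also assume that $g$ is a rational function. Apply Proposition 3.1 on $\overline{X'}$ to $\kappa(g)$ and $K=\{x'\}$. The torsor $c'$ has a point over $x'$ with completed residue field $\mathcal H(x')(g^{1/N})$. Hence $g^{1/N}\in L_x$.

If $x$ has type 2, take $N=\ell$ and a $g$ whose reduction has at least three simple zeros. The new residue curve has positive genus by Riemann–Hurwitz. ∎

## 4. Hodge–Tate forms are pointwise dense

From now on $X$ is any hyperbolic curve. Put
$$V_X=\varinjlim_{X'}H^1(X',\mathbf Z_p(1))\otimes\mathbf Q=\varinjlim_{X'}\mathrm{Hom}_{\rm cont}(\Pi_{X'},\mathbf Q_p).$$

The bundle of differentials on $\overline X$ with logarithmic poles at the cusps pulls back to the corresponding bundle on each $\overline{X'}$. Fix a continuous metric on it, and pull the metric back to every level. For $x\in\widehat X$, let $\Omega_x$ be the completed union of the fibres at the points $x'$. It is a line over $C$ if $x$ has type 1, and a line over the completion of $L_x$ otherwise.

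For $c\in V_X$, write $c(x)\in\Omega_x$ for the value of $\mathrm{HT}(c)$. Let $V_x$ be the closure of $\{c(x):c\in V_X\}$. It is a $\mathbf Q_p$-subspace of $\Omega_x$.

**Proposition 4.1.** *If $x$ is not a cusp, then $V_x=\Omega_x$. If $x$ is a cusp, then $\dim_{\mathbf Q_p}V_x=1$.*

*Proof.* At a cusp, the value of $\mathrm{HT}(c)$ is given by its residue, which lies in $\mathbf Q_p$. A nonzero residue occurs on any level with at least two cusps. Now suppose that $x$ is not a cusp.

*Step 1. If $f$ is a rational function on $X'$ with no zero or pole at $x'$, then $(df/f)(x)\in V_x$.*

We may assume that $\overline{X'}$ has genus at least $2$. Choose an open neighbourhood $U$ of $x'$ whose closure avoids the zeros and poles of $f$. Since $\overline{X'}$ is the inverse limit of its skeleta, we can take $U$ to be the preimage of an open subset of the skeleton of a semistable model.

Every type 1 point of $U$ lies in an open disc $\Delta\subset U$ that is a component of the complement of the skeleton. Let $\|\cdot\|$ be the metric on $\Omega^1$ defined by the dualizing sheaf of the model. If $t$ identifies $\Delta$ with the open unit disc, then $\|dt\|=1$ on $\Delta$.

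For each $n$, Theorem 3.2 gives a cover of $\overline{X'}$, a section $e_n$ over $U$, and a class modulo $p^n$ on the cover whose pullback by $e_n$ is $\kappa(f)$. Lift this class to a class $c_n$ with coefficients in $\mathbf Z_p(1)$. This is possible because the abelianized fundamental group of a curve is free over $\widehat{\mathbf Z}$. Lemma 2.1 gives
$$\|e_n^*\mathrm{HT}(c_n)-df/f\|\le|p|^n$$
at all type 1 points of $U$, and hence at $x'$ by continuity. Identify the cover with a level so that $x$ maps to $e_n(x')$. The metric $\|\cdot\|$ does not depend on $n$, so $c_n(x)\to(df/f)(x)$.

*Step 2. Exact forms.*

If $f$ is regular at $x'$, then $df=\lim p^{-n}\,d\log(1+p^nf)$ at $x$, so $df(x)\in V_x$. This finishes the proof for classical $x$. For the other points, Lemma 2.3 and the density of rational functions in $\mathcal H(x')$ give $dF\in V_x$ for all $F\in L_x$.

*Step 3. For $x$ of type 2, 3 or 4, the exact forms $dF$ are dense in $\Omega_x$.*

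Let $\eta\in\Omega_x$ be defined over $H=\mathcal H(x')$. We find $F\in L_x$ with
$$|\eta-dF|\le|p|^{1/p}|\eta|.\tag{1}$$
The form $\eta-dF$ is again defined at a finite level, so iterating (1) proves the claim.

Put $B=\sup_{g\in H^\times}|dg/g|$. By Lemma 2.3, $0<B<\infty$. Choose $t\in H^\times$ with $|dt/t|\ge|p|^{1/4}B$. Multiply it by a constant so that $|p|^{1/4}\le|t|\le1$. Then
$$|dg|\le|p|^{-1/2}|g\,dt|\qquad\text{for all }g\in H.$$

By Corollary 3.3, there are $s,s_1\in L_x$ with $s^p=t$ and $s_1^p=1+t$. Since $(1+s-s_1)^p\equiv0 \bmod p$, we have $|1+s-s_1|\le|p|^{1/p}$. Put
$$\xi=\frac p{p+1}\big(s_1^{p+1}-s^{p+1}\big).$$
Then $|\xi|\le|p|$ and $d\xi=(s_1-s)\,dt$. Writing $\eta=g\,dt$, we get
$$\eta-d(g\xi)=(1+s-s_1)\eta-\xi\,dg .$$
The two terms have norms at most $|p|^{1/p}|\eta|$ and $|p|^{1/2}|\eta|$. This proves (1). ∎

## 5. Recovering the topological space

Fix an isomorphism $\alpha:\Pi_X\to\Pi_Y$ such that $\alpha$ and $\alpha^{-1}$ preserve elliptic subgroups. Let $Y'$ be the level corresponding to $X'$. For a class $c$ on $X'$, put $\alpha c=c\circ\alpha^{-1}$, a class on $Y'$.

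The following is a profinite version of results of Mochizuki [M2] and Lepage [L2, L3].

**Proposition 5.1.** *There is a unique $\alpha$-equivariant homeomorphism $h:\widehat X\to\widehat Y$. It induces bijections on type 2 points and on classical points.*

*Proof. Step 1. If $x$ has type 2 and $D_x\subset D_z$, then $x=z$.*

Otherwise, choose a level where $x'\ne z'$ and $x'$ has positive genus. By (T3), some character of $\Pi_{X'}$ is nonzero on $D_x\cap\Pi_{X'}$ and zero on $D_z\cap\Pi_{X'}$. This is a contradiction. Since type 2 points are dense, Step 1 also proves the uniqueness of $h$.

*Step 2. Type 2 points.*

Let $x$ have type 2. By hypothesis, $\alpha(D_x)\subset D_y$ and $\alpha^{-1}(D_y)\subset D_z$ for some $y$ and $z$. By Step 1, $z=x$, so $\alpha(D_x)=D_y$.

By Corollary 3.3 and Kummer theory, $D_x$ has $(\mathbf Z/\ell)^2$ as a quotient. Decomposition groups at points of other types have no such quotient, since they are extensions of a procyclic group by a pro-$p$ group. For types 3 and 4, this holds because the residue field is algebraically closed and the value group is $\mathbf Q\oplus\mathbf Z$ or $\mathbf Q$. So $y$ has type 2, and it is unique by Step 1.

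Setting $h(x)=y$ gives an equivariant bijection on type 2 points. It descends to a bijection between the type 2 points of $X'$ and $Y'$, which matches those in the support of $c$ with those in the support of $\alpha c$. By (T1), a support is the closure of its type 2 points. Hence minimal supports correspond.

*Step 3. Let $\Sigma$ be a finite set of type 2 points of $X'$. If type 2 points $a\ne b$ lie in one component of $\overline{X'}\setminus \Sigma$, then $h(a),h(b)$ lie in one component of $\overline{Y'}\setminus h(\Sigma)$.*

Take a Galois cover of $X'$ on which all points over $a$ and $b$ have positive genus. On it there is an arc avoiding the preimage of $\Sigma$ that joins a point $v$ over $a$ to a point $w$ over $b$. By (T3), there is a $\mu_\ell$-torsor $X''$ with support $\{v,w\}$. Two lifts of the arc form an embedded circle in $X''$.

This circle is a minimal support. It contains points over $a$ and $b$, and none over $\Sigma$. The corresponding support on $\overline{Y''}$ is minimal, hence connected. It contains points over $h(a)$ and $h(b)$, and none over $h(\Sigma)$. Projecting it to $\overline{Y'}$ proves the claim.

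*Step 4. Extension.*

Let $\Gamma\subset\overline{X'}\times\overline{Y'}$ be the closure of the graph of $h$. It is compact and surjects onto both factors. Suppose that it contains $(a,b_1)$ and $(a,b_2)$ with $b_1\ne b_2$.

Every point of a Berkovich curve has a basis of open neighbourhoods whose boundaries are finite sets of type 2 points. So we can choose $\Sigma$ with $a\notin \Sigma$ such that $b_1,b_2$ lie in different components of $\overline{Y'}\setminus h(\Sigma)$. The component of $a$ in $\overline{X'}\setminus \Sigma$ is open. It therefore contains type 2 points mapping into each of those two components, which contradicts Step 3.

By symmetry, $\Gamma$ is the graph of a homeomorphism. These homeomorphisms commute with transition maps and Galois actions, because they do so on dense sets. Their limit is the required $h$.

*Step 5. Classical points.*

It suffices to show that $x$ is classical exactly when $D_x=1$. This is clear for type 1 points. For the other types, $L_x$ contains all $p$-power roots of a nonconstant function, by Corollary 3.3. The field $\mathcal H(x_0)$ does not, by Lemma 2.3. So $D_x\ne1$. ∎

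## 6. Transporting differential forms

For $c\in V_X$ defined on $X'$ and a type 2 point $z\in X'$, let $m_z(c)$ be the maximum of $|c|$ on a decomposition group of $z$ in $\Pi_{X'}$. By equivariance,
$$m_{h(z)}(\alpha c)=m_z(c).\tag{2}$$

**Lemma 6.1.** *Let $t$ be a coordinate at a classical point $a\in X'$, and put $\lambda=(\mathrm{HT}(c)/dt)(a)$. Let $r(z)$ be the radius of $z$ in this coordinate. As $z\to a$ through type 2 points,*
$$|\lambda|\le\liminf\frac{m_z(c)}{r(z)}\le\limsup\frac{m_z(c)}{r(z)}\le p^2|\lambda| .$$

*Proof.* By scaling, we may assume that $c$ has values in $\mathbf Z_p$. By Lemma 2.1, on a small disc around $a$ we have $c=\kappa(\exp\varphi)$, with $\varphi(a)=0$ and $\varphi'(a)=\lambda$.

The inequality $m_z(c)\le|p|^n$ means that $\exp\varphi$ is a $p^n$-th power in $\mathcal H(z)$. By Lemma 2.3, it implies $|\varphi'(z)|\le|p|^n/r(z)$. Hence $|\varphi'(z)|\le m_z(c)/r(z)$, which gives the first inequality.

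The point $z$ is the boundary point of a closed disc, with some centre $b$. Let $\delta_z$ be the supremum of $|\varphi-\varphi(b)|$ on this disc. If $\delta_z<|p|^{n+1}$, then $\exp((\varphi-\varphi(b))/p^n)$ converges on the disc, so $m_z(c)\le|p|^n$. It follows that $m_z(c)\le p^2\delta_z$. The Taylor expansion of $\varphi$ gives $\limsup\delta_z/r(z)\le|\lambda|$. ∎

**Proposition 6.2.** *There is a constant $M$ such that, for all $c\in V_X$ and all $x\in\widehat X$,*
$$M^{-1}|c(x)|\le|(\alpha c)(hx)|\le M|c(x)| .$$

*Proof.* Let $x$ be classical, and suppose that $c_0(x)\ne0$ and $|c(x)|\le|c_0(x)|$. Work on a level where $c$ and $c_0$ are both defined. Lemma 6.1 gives $\limsup m_z(c)/m_z(c_0)\le p^2$ as $z\to x'$. By (2), Proposition 5.1, and Lemma 6.1 on $Y'$, we get
$$|(\alpha c)(hx)|\le p^4\,|(\alpha c_0)(hx)|.\tag{3}$$
The constant in (3) does not depend on the level.

By Proposition 4.1 and compactness, there are $c_1,\dots,c_k\in V_X$ and $\varepsilon>0$ with $\max_j|c_j(x)|\ge\varepsilon$ for all $x\in\widehat X$. The norms of the forms $\mathrm{HT}(\alpha c_j)$ on $\widehat Y$ have a common bound $B$. By (3), at a classical point, $|c(x)|\le\varepsilon$ implies $|(\alpha c)(hx)|\le p^4B$.

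Scaling $c$ by powers of $p$ gives the upper bound at classical points, with $M=p^5B/\varepsilon$. It extends to all points by density and continuity. The lower bound follows by symmetry, after enlarging $M$. ∎

Thus $c(x)\mapsto(\alpha c)(hx)$ extends to a $\mathbf Q_p$-linear bijection
$$T_x:V_x\to V_{hx},$$
and both $T_x$ and its inverse have norm at most $M$. The family $(T_x)$ is $\alpha$-equivariant, by the functoriality of $\mathrm{HT}$. Comparing dimensions in Proposition 4.1 shows that $h$ matches cusps with cusps. At every other point, $T_x$ is a bijection $\Omega_x\to\Omega_{hx}$.

**Proposition 6.3.** *For each level there is an additive bijection*
$$T:H^0(\overline{X'},\Omega^1)\to H^0(\overline{Y'},\Omega^1)$$
*with $(T\omega)(hx)=T_x(\omega(x))$ for all $x\in\widehat X$.*

*Proof.* Let $\omega\in H^0(\overline{X'},\Omega^1)$. As a logarithmic form, it vanishes at the cusps. So $\omega(x)\in V_x$ for every $x$, and we may define $s(hx)=T_x(\omega(x))$. The family $s$ is invariant under $\Pi_{Y'}$.

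Given $x$ and $\varepsilon>0$, choose $c\in V_X$ with $|\omega(x)-c(x)|<\varepsilon$. The same inequality holds on a neighbourhood $U$ of $x$. Hence
$$|s-\mathrm{HT}(\alpha c)|\le M\varepsilon\quad\text{on the open set }h(U).\tag{4}$$

We claim that $s$ is an analytic form on $Y'$. Let $W\subset Y'$ be a strictly affinoid domain on which $\Omega^1$ is trivial, and regard $s$ as a function on the preimage of $W$ in $\widehat Y$. This preimage is compact, so after scaling we have $|s|\le1$.

Fix $n$. By (4) and compactness, there is a Galois level over $Y'$ on which the preimage $W''$ of $W$ is covered by finitely many open sets, each carrying an analytic function $f_j$ with $|s-f_j|\le|p|^n$. The $f_j$ glue to a section of the étale sheaf $\mathcal O^+/p^n$ on $W''$. This section does not depend on the choice of the $f_j$, and it is Galois invariant because $s$ is. So it descends to $W$.

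As $n$ varies, these sections define an element of $\widehat{\mathcal O}^+(W)$. By (H1), this element is an analytic function on $W$. It is within $|p|^n$ of $s$ at every point for every $n$, so it equals $s$. This proves the claim.

The bound $|s(hx)|\le M|\omega(x)|$ shows that $s$, as a logarithmic form, is bounded and tends to $0$ at the cusps. So it extends to a holomorphic form $T\omega$ on $\overline{Y'}$, which is algebraic by GAGA. The map $T$ is additive, and the same construction for $\alpha^{-1}$ gives its inverse. ∎

## 7. Proofs of the main theorems

**Lemma 7.1.** *If $\overline{X'}$ has genus $g\ge2$, there is $\sigma\in G$ with $T(a\omega)=\sigma(a)T\omega$ for all $a\in C$ and all $\omega$.*

*Proof.* The canonical image of $\overline{X'}$ lies in no hyperplane. So there are classical points $x_1,\dots,x_{g+1}$ such that evaluation at any $g$ of them is bijective on $H^0(\overline{X'},\Omega^1)$. Since $T$ and the $T_{x_i}$ are bijections, the points $hx_i$ have the same property on $\overline{Y'}$.

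Choose bases of the lines $\Omega_{x_i}$ and $\Omega_{hx_i}$ so that evaluation identifies both spaces of forms with
$$\{(a_1,\dots,a_{g+1})\in C^{g+1}:\ \textstyle\sum a_i=0\}.$$
The map $T$ acts coordinatewise, by continuous additive bijections $T_i$ of $C$. Applying $T$ to vectors whose only nonzero entries are $a$ and $-a$ shows that all $T_i$ are equal to one map $\sigma$. After rescaling the bases on the $Y$ side by a common constant, we have $\sigma(1)=1$.

Let $\omega_1=(1,0,\dots,0,-1)$ and $\omega_2=(0,1,0,\dots,0,-1)$, and put $\eta_i=T\omega_i$. Take a classical point $x$ with $\omega_2(x)\ne0$, so that $\eta_2(hx)\neq0$. Put
$$\lambda=(\omega_1/\omega_2)(x),\qquad \mu=(\eta_1/\eta_2)(hx).$$
For every $a\in C$, the form $a\omega_1-\lambda a\omega_2$ vanishes at $x$. Hence $\sigma(a)\eta_1-\sigma(\lambda a)\eta_2$ vanishes at $hx$, that is, $\sigma(\lambda a)=\mu\,\sigma(a)$. Taking $a=1$ gives $\mu=\sigma(\lambda)$.

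The nonconstant function $\omega_1/\omega_2$ takes all but finitely many values at such points $x$. So $\sigma(\lambda a)=\sigma(\lambda)\sigma(a)$ for all but finitely many $\lambda$, and then for all $\lambda$ by additivity. Thus $\sigma$ is a continuous field automorphism, and $T$ is $\sigma$-semilinear. ∎

### Proof of Theorem C

A $G$-isomorphism induces an equivariant homeomorphism $\widehat X\to\widehat Y$, so it preserves elliptic subgroups.

Conversely, let $\alpha$ be as in §5. On all sufficiently high levels, $\overline{X'}$ and $\overline{Y'}$ are nonhyperelliptic of genus at least $3$. Indeed, an étale $(\mathbf Z/3)^2$-cover of a proper curve of genus at least $2$ is nonhyperelliptic, because $(\mathbf Z/3)^2$ does not embed in $PGL_2(C)$. Every curve dominating such a cover is then nonhyperelliptic too.

The maps $T$ commute with pullback, so Lemma 7.1 gives the same $\sigma$ on all these levels. The semilinear map $T$ induces a semilinear isomorphism between the canonical projective spaces. It sends the hyperplane of forms vanishing at a classical point $x$ to the hyperplane of forms vanishing at $hx$. So it carries the canonically embedded set $X'(C)$ onto $Y'(C)$. It therefore restricts to a $G$-isomorphism $X'\to Y'$ that agrees with $h$ on classical points.

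These isomorphisms commute with transition maps and Galois actions, since they do so on points and all lie over the same element of $G$. They form an $\alpha$-equivariant isomorphism of the universal pro-covers. Its quotient is a $G$-isomorphism $X\to Y$ inducing $\alpha$.

For uniqueness, suppose that $\phi_1$ and $\phi_2$ induce the same outer isomorphism. They have lifts to the pro-covers that are equivariant for the same $\alpha$. By the uniqueness of $h$, the automorphism $\phi=\phi_2^{-1}\phi_1$ fixes every closed point of $\overline X$. For a nonconstant rational function $f$, it thus preserves the divisors of $f$ and of $f-1$. This forces $\phi^*f=f$, so $\phi=\mathrm{id}$. ∎

### Proof of Theorem A

We use three facts from [An, §§4.4–4.5 and Corollary 6.2.2].

- We have $\pi_1^{\rm temp}(X)=\varprojlim\Delta_{X'}$ over a cofinal sequence of Galois covers $X'$. Here $\Delta_{X'}$ is the discrete group of deck transformations over $X$ of the universal topological cover of $X'$.
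- The group $\pi_1^{\rm temp}(X)$ embeds in its profinite completion, which is $\Pi_X$.
- It is its own normalizer in $\Pi_X$.

We claim that the elliptic subgroups of $\Pi_X$ are exactly the conjugates of the compact subgroups of $\pi_1^{\rm temp}(X)$.

A compact subgroup has finite image in $\Delta_{X'}$. This image fixes a point of the tree that is the universal cover of the stable dual graph of $X'$. So the subgroup is elliptic.

Conversely, given $x_0\in\overline X$, choose compatible lifts of $x_0$ to the universal topological covers of the $\overline{X'}$. The topological fundamental group of $\overline{X'}$ acts freely and transitively on the fibres of its universal cover. So the stabilizer of the lift in $\Delta_{X'}$ maps isomorphically onto the corresponding stabilizer in $\mathrm{Gal}(X'/X)$. The limit of these finite groups is a compact subgroup of $\pi_1^{\rm temp}(X)$, equal to $D_x$ for some $x$ over $x_0$. All points over $x_0$ are conjugate, which proves the claim.

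Now let $\beta:\pi_1^{\rm temp}(X)\to\pi_1^{\rm temp}(Y)$ be an isomorphism. By the claim and Theorem C, its profinite completion is induced by a unique $G$-isomorphism $\phi$. Then $\beta\circ\phi_*^{-1}$ is conjugation by an element of $\Pi_Y$. This element normalizes $\pi_1^{\rm temp}(Y)$, so it belongs to $\pi_1^{\rm temp}(Y)$. This proves surjectivity. Injectivity follows from the uniqueness in Theorem C. ∎

### Proof of Corollary B

The curve $X=\mathbf P^1_C\setminus\{0,1,\infty\}$ and its six automorphisms are defined over $\mathbf Q$. Hence $\mathrm{Isom}_G(X,X)=G\times S_3$, and (1) follows from Theorem A.

By definition, the elements of $GT_p^{(4)}$ commute with $S_3$. The centralizer of $S_3$ in $G\times S_3$ is $G$. Since $G\subset GT_p\subset GT_p^{(4)}$ [An, §8.7], both groups equal $G$. As $G$ is compact, it is closed in $\widehat{GT}$, so $\widehat{GT}_p=G$ as well. ∎

This answers the two questions in [An, §6.2]. First, each tempered cover above, with its deck group $\Delta_{X'}$, is defined over a finite extension of $\mathbf Q_p$ [An, §5.1]. So the bijection $G\times S_3\to\mathrm{Out}\,\pi_1^{\rm temp}(X)$ is continuous for André's inverse limit topology, and the target is therefore profinite. Second, $G$ acts by scalars on $\Pi_X^{\rm ab}=\widehat{\mathbf Z}^2$. So the image of $\mathrm{Out}\,\pi_1^{\rm temp}(X)$ in $GL_2(\widehat{\mathbf Z})$ is finite modulo scalars, and the map is not surjective.
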